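# Crystallization at positive temperature for a finite-range pair potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and every Bravais lattice $\Gamma\subset\mathbb R^d$, we construct a translation-invariant, finite-range, hard-core pair potential for identical point particles that crystallizes at all sufficiently low positive temperatures. For an open interval of chemical potentials, there is a Gibbs measure with Bragg peaks whose group of translation symmetries is exactly $\Gamma$. No reference lattice or restriction on defects is imposed. A variant of the potential has a first-order phase transition. The potentials are not rotation invariant.

## 1. Introduction

Let $\varphi:\mathbb R^d\to\mathbb R\cup\{+\infty\}$ be even and Borel. We call $\varphi$ a *step potential* if it takes finitely many values, equals $+\infty$ near the origin, and vanishes outside a bounded set. Such a potential is superstable.

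At chemical potential $\mu$, a finite configuration $\omega$ has energy
$$\mathcal E(\omega)=\sum_{\{x,y\}\subset\omega}\varphi(x-y)-\mu\,\#\omega .$$
A configuration is *allowed* if all its pair energies are finite. Finite-volume Gibbs measures are proportional to $e^{-\beta\mathcal E(\omega)}d\omega$, where $d\omega=\sum_k\frac1{k!}dx_1\cdots dx_k$. Infinite-volume Gibbs measures are defined by the DLR equations.

The crystallization problem asks for Gibbs measures that are periodic but not translation invariant [2, 3].

**Theorem 1.** *Let $d\ge3$, and let $\Gamma\subset\mathbb R^d$ be a Bravais lattice with reciprocal basis $k_1,\dots,k_d$. There are a step potential $\varphi$, a nonempty open interval $I$, and constants $\beta_0,c>0$ such that the following hold for all $\beta\ge\beta_0$ and $\mu\in I$.*

*(a) There is a Gibbs measure whose group of translation symmetries is exactly $\Gamma$. Its one-particle density has a nonzero Fourier coefficient at each $k_\alpha$.*

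*(b) Along a sequence of integers $L\to\infty$, the Gibbs measures on the tori $\mathbb R^d/L\Gamma$ satisfy*
$$\mathbb E\Big|\sum_{x\in\omega}e^{ik_\alpha\cdot x}\Big|^2\ge cL^{2d},\qquad \alpha=1,\dots,d.$$

In particular, $\Gamma$ may be the bcc or the fcc lattice. At small activity the Gibbs measure is unique and translation invariant [4]. So at each $\beta\ge\beta_0$ the system passes from a fluid to a crystal as $\mu$ increases.

**Theorem 2.** *Let $d\ge3$. There are a step potential, a number $\beta_c\in(0,\infty)$, and a nonempty open interval $I$ such that, for every $\mu\in I$, the pressure is not differentiable in $\beta$ at $\beta_c$.*

### Previous results

Sütő [1] found bcc and fcc ground states for a class of pair potentials, which are not assumed to be rotation invariant. Other ground-state theorems include [5, 6]. These do not imply order at positive temperature. Indeed, a repulsive potential can have lattice ground states and a unique Gibbs measure at every activity [7].

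At positive temperature, positional or orientational order was known in the following settings:

- one-dimensional and quasi-one-dimensional Coulomb systems [8];
- non-explicit interactions of infinite range, obtained by Israel's convexity method [9];
- models in which a local crystal structure or a reference lattice is built in [3, 10, 11].

In the plane, translation symmetry cannot break for broad classes of short-range potentials [12].

Continuum phase transitions were known for two species [13], for particles with an orientation [14], for many-body interactions [15], and for pair potentials that depend on a fixed partition of space [16]. For one species with a translation-invariant pair potential in three dimensions, two recent preprints [17] obtain a first-order transition. Their potentials are radial with long-range tails, the better decay bound being $O(|x|^{-3-1/32})$.

To my knowledge, crystallization at positive temperature had not been proved for any finite-range, translation-invariant pair potential in $\mathbb R^d$. Nor had any phase transition been proved for identical point particles with such a potential.

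### Scope

These are existence theorems for designed potentials. The potentials are anisotropic and their constants are very large. In Theorem 1 the period is much smaller than the distance between particles, and the order we establish is carried by a positive fraction of the particles. The problem for radial potentials, including hard spheres and Lennard-Jones, remains open.

### Idea of the proof

The potential makes particles assemble into *molecules*. A molecule consists of a nearly rigid *cage* and one further particle, its *pointer*. The pointer moves freely in one of several unit cubes inside the cage. Its position modulo $\mathbb Z^d$ is a spin, called its *phase*. The choice of cube is a discrete *label*.

There are two kinds of molecules, *hubs* and *links*. A link can bind to two hubs, and then it couples their phases.

The main difficulty is that incomplete molecules occur at every positive temperature, and a pair potential also couples pointers to them. A parity rule on the labels makes these unwanted couplings cancel exactly. Given all other particles, the hub phases are then exactly ferromagnetic XY spins on a random graph.

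A local energy argument shows that this graph is well connected, so the spins order. Since the spins are positions modulo $\mathbb Z^d$, their order is positional order. We never have to prove that the cages order.

### Notation

We write $|x|$ for the maximum norm of a vector, $B(x,r)$ for the open cube of radius $r$, and $\mathbb T=\mathbb R/\mathbb Z$.

It suffices to treat $\Gamma=\mathbb Z^d$. A linear change of variables $A$ only shifts $\mu$ by $\beta^{-1}\log|\det A|$, which is absorbed by shrinking $I$ and increasing $\beta_0$.

## 2. Tools

We use three published results.

**Ginibre's inequality [18].** Let $\mathcal K$ be the uniform closure of the polynomials with nonnegative coefficients in the functions $\cos 2\pi(\nu\cdot\theta)$, where $\nu\in\mathbb Z^V$, $\theta\in\mathbb T^V$ and $V$ is finite. If $H,F,G\in\mathcal K$, then under the probability measure proportional to $e^{H}d\theta$,
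$$\langle F\rangle\ge0,\qquad \langle FG\rangle\ge\langle F\rangle\langle G\rangle .$$
In particular, correlations of ferromagnetic XY models increase with the couplings.

**Long-range order [19].** Write $C_{zz'}=\cos2\pi(\theta_z-\theta_{z'})$. For $d\ge3$ and all sufficiently large $\kappa$, the nearest-neighbour XY model on $(\mathbb Z/\ell\mathbb Z)^d$ with coupling $\kappa/2$ satisfies
$$\sum_{z,z'}\langle C_{zz'}\rangle\ge\tfrac12\ell^{2d}\quad\text{for all large even }\ell. \tag{1}$$
Fix such a $\kappa$. Both results above also hold for Ising spins, $\theta_z\in\{0,\frac12\}$.

**Domination by product measures [20].** For all $\Delta$ and $p<1$ there is $p'<1$ with the following property. Consider a $\{0,1\}$-valued field on a graph of degree at most $\Delta$. Suppose each variable equals $1$ with probability at least $p'$, conditionally on all other nonadjacent variables. Then the field dominates independent Bernoulli$(p)$ variables.

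The next lemma is a bond version of an argument of Dario and Garban [21], who used Wells' inequality.

Take a finite graph with couplings $0\le\kappa_e\le\kappa$, possibly with one spin fixed at $0$. For a set $O$ of edges, let $\langle\cdot\rangle_O$ and $Z_O$ be the expectation and partition function for the weight $\exp\sum_{e\in O}\kappa_eC_e$. Let $\langle\cdot\rangle_*$ refer to the model with all edges present and couplings $\kappa_e/2$.

**Lemma 3.** *If a random set $O$ dominates bond percolation with parameter $p_\kappa=e^\kappa/(1+e^\kappa)$, then $\mathbb E\langle C_{zz'}\rangle_O\ge\langle C_{zz'}\rangle_*$.*

*Proof.* Since $Z_{O\cup\{e\}}\le e^\kappa Z_O$, the probability measure proportional to $Z_O$ is dominated by this percolation. The function $O\mapsto\langle C_{zz'}\rangle_O$ is increasing. Using $1+e^x=2e^{x/2}\cosh(x/2)$, we get
$$\mathbb E\langle C_{zz'}\rangle_O\ge\frac{\sum_OZ_O\langle C_{zz'}\rangle_O}{\sum_OZ_O}=\frac{\langle C_{zz'}G\rangle_*}{\langle G\rangle_*},\qquad G=\prod_e\cosh(\kappa_eC_e/2).$$
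Since $G\in\mathcal K$, Ginibre's inequality finishes the proof. ∎

Finally, let $\mathcal U=\{10^ke_1:k\ge1\}$. We will twice use the following Sidon property:
$$u_1,\dots,u_4\in\mathcal U,\quad |u_1+u_2-u_3-u_4|<10\quad\Longrightarrow\quad\{u_1,u_2\}=\{u_3,u_4\}. \tag{2}$$

## 3. The potential

Each choice below depends only on earlier choices.

### 3.1. Phase constraints

Choose $\delta>0$ so small that $(1-\delta^2\partial_t^2)e^{\kappa\cos2\pi t}>0$. Define even continuous functions $f_1,f_2:\mathbb T\to(0,1]$ by
$$f_1(t)\propto\sum_{k\in\mathbb Z}e^{-|t+k|/\delta},\qquad f_2(t)\propto(1-\delta^2\partial_t^2)e^{\kappa\cos2\pi t}.$$
The Fourier coefficients of $f_1$ are proportional to $(1+4\pi^2\delta^2k^2)^{-1}$. Hence both functions have positive, summable Fourier coefficients, and
$$(f_1*f_2)(t)\propto e^{\kappa\cos2\pi t}. \tag{3}$$

For $\alpha\in\{1,\dots,d\}$ and $i\in\{1,2\}$, with coordinate indices taken modulo $d$, put
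$$A_{\alpha,i}=\{x\in\mathbb R^d:\ 2\operatorname{dist}(x_{\alpha+i},\mathbb Z)<f_i(x_\alpha)\}.$$
These sets are symmetric and $\mathbb Z^d$-periodic.

### 3.2. Types of molecules

For each $\alpha\in\{1,\dots,d\}$ and $w\in\{-18,\dots,18\}^d$, choose a set $U_{\alpha,w}\subset\mathcal U$ with $4\cdot100^d+1$ elements. Choose these sets pairwise disjoint. Let $K\ge100$ be an integer bounding the norms of all their elements.

A *link type* is a tuple $\gamma=(\alpha,w,c_1,c_2)$ with
$$c_1\in20Ke_2+U_{\alpha,w},\qquad c_2\in\mathbb Z^d,\qquad |c_1-c_2-Kw/2|\le K/4+1. \tag{4}$$
Both $c_1$ and $c_2$ belong to
$$\mathcal C=\{c\in\mathbb Z^d:|c|\le30K,\ c\cdot e_2\ge10K\},$$
which is disjoint from $-\mathcal C$. There is one further type, the *hub type* $H$.

Set
$$N=(41K)^d,\quad n_0=2^d+1,\quad n=13N^2n_0,\quad g=4Nn_0n,\quad W=2Ng+Nn^2g+2 .$$
Each type $\tau$ has a particle number $n_\tau$ and a target energy $E_\tau$:
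$$n_H=n,\quad E_H=-2Ng;\qquad n_\gamma=n_0,\quad E_\gamma=\tfrac32g .$$
Define $J_\tau$ by
$$Wn_\tau-J_\tau\binom{n_\tau}2=E_\tau .$$
The interval of chemical potentials is $I=\{\mu:|\mu+W|<1/(Nn)\}$.

### 3.3. Sites and labels

Type $\tau$ has $n_\tau-1$ *cage sites*, numbered from $1$. The first is its *anchor*. It also has one *pointer site* for each *label*, where labels are defined as follows.

- A hub label assigns a subset of $\{1,\dots,n_0-1\}$ to each element of $\mathcal C\cup-\mathcal C$.
- A link label assigns a subset of $\{1,\dots,n-1\}$ to each element of $\{1,2\}$.

The arguments of a label are called *slots*. Thus the entry in each slot is a set of cage sites of a possible partner. We identify pointer sites with their labels. Sites of different types are distinct, and $\Sigma$ is the finite set of all sites.

Choose vectors $t_a\in\mathbb R^d$, $a\in\Sigma$, with two properties.

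- **(T1)** $|\sum_a\nu_at_a|\ge100$ for every nonzero $\nu\in\mathbb Z^\Sigma$ with $\sum_a|\nu_a|\le6$.
- **(T2)** For each pointer site $s$ and each orthant, there is a cage site $a$ of the same type such that $t_a-t_s$ lies in that orthant and has all coordinates of absolute value at least $100$.

To obtain them, put the pointer sites near $0$. Put the cage sites of each type near the points of $\{\pm1\}^d$, using every such point. Make all first coordinates rationally independent, and dilate.

Fix an integer $r\ge100+2\max_a|t_a|$. Write $[a]$ for the basis vector of $\mathbb Z^\Sigma$ corresponding to $a$.

### 3.4. Docking points

A *port* is a triple $p=(\gamma,i,\sigma)$, where $\gamma$ is a link type, $i\in\{1,2\}$ is an *end* of the link, and $\sigma=\pm1$. The *cell index* of the port is the vector $c_i$ of $\gamma$.

Choose disjoint three-element subsets $S_p$ of $100r\,\mathcal U$, one for each port, and one more such subset $S_0$. Let $S$ be their union. Choose distinct primes $q_c>10\max_{s\in S}|s|$, one for each $c\in\mathcal C$. Put
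$$\Lambda=100N\prod_{c\in\mathcal C}q_c,\qquad D=K\Lambda,\qquad Q_c=B(\Lambda c,\Lambda/2)\quad(c\in\mathbb Z^d).$$

For a port $p$ with cell index $c$, let
$$\mathcal A_p=\{v\in S_p+q_c\mathbb Z^d:\ B(v,100r)\subset Q_c\},\qquad \mathcal A=\bigcup_p\mathcal A_p .$$
The sets $\mathcal A_p$ are disjoint. Distinct points of $\mathcal A\cup-\mathcal A$ are at least $200r$ apart.

### 3.5. Definition of $\varphi$

**Core: $|x|<2\Lambda$.** Here $\varphi=+\infty$ except in the following wells. Let $a\ne b$ be sites of the same type $\tau$, not both pointer sites. Then $\varphi=-J_\tau$ on an open cube centred at $t_a-t_b$. Its radius is:

- $1$ for two cage sites;
- $\frac12$ for the anchor and a pointer site;
- $2$ for any other cage site and a pointer site.

**Shoulder: $2\Lambda\le|x|<D+\Lambda/2$.** Here $\varphi=1$.

**Shell: $D+\Lambda/2\le|x|<D+\Lambda/2+10r$.** Here $\varphi=+\infty$.

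**Docks: the cubes $\pm B(v,10r)$, $v\in\mathcal A$.** Let $v\in\mathcal A_{(\gamma,i,\sigma)}$ with $\gamma=(\alpha,w,c_1,c_2)$. For every hub site $a$ and every site $b$ of type $\gamma$, there is an open cubic well centred at $v+t_b-\sigma t_a$:

| $a$ | $b$ | radius | value of $\varphi(x)$ |
|---|---|---|---|
| cage | cage | 4 | $-g$ if both are anchors, otherwise $0$ |
| pointer | cage | 8 | $0$ if $b\notin a(\sigma c_i)$ |
| cage | pointer | 8 | $0$ if $a\notin b(i)$ |
| pointer | pointer | 16 | $0$ if $\#a(\sigma c_i)+\#b(i)+\mathbf 1[x\notin A_{\alpha,i}]$ is even |

At all other points of $B(v,10r)$, including those where the stated condition fails, $\varphi=+\infty$. On $-B(v,10r)$, define $\varphi$ by evenness.

**Outer region: everywhere else.** Here $\varphi=0$.

By (T1), the wells are disjoint and avoid a neighbourhood of $0$. So $\varphi$ is a step potential. Its range is less than $31D$.

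## 4. The exact spin model

We work on the torus of side $L=5D\ell$, with $\ell$ large and even.

### 4.1. Clusters

In an allowed configuration, two particles at distance less than $2\Lambda$ are at distance less than $r$. Hence being at distance less than $2\Lambda$ is an equivalence relation. Its classes are called *clusters*. At most $N$ clusters meet any cube of radius $40D$.

**Lemma 4.** *For each cluster there are a type $\tau$, a sign $\chi$, and an injection $x\mapsto a(x)$ into the sites of type $\tau$ such that each difference $x-y$, $x\ne y$, lies in the core well centred at $\chi(t_{a(x)}-t_{a(y)})$. At most one pointer site is used. These data are unique if the cluster has at least three particles.*

*Proof.* For $x\ne y$, the well containing $x-y$ determines a vector $\nu(x,y)=[a]-[b]$. By (T1), $\nu(x,y)+\nu(y,z)=\nu(x,z)$.

Fix a particle $x_0$ and write $\nu(x,x_0)=[a_x]-[b_x]$. The difference of any two of these vectors again has the form $[a]-[b]$. So any two pairs $(a_x,b_x)$ agree in exactly one coordinate. It follows that either all the $b_x$ agree or all the $a_x$ agree.

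These alternatives give $\chi=+1$ and $\chi=-1$, and each determines the sites. They are mutually exclusive when there are at least three particles. Finally, core wells only join sites of one type, and never join two pointer sites. ∎

A cluster of type $\tau$ with $n_\tau$ particles is a *molecule*, and $\chi$ is its *sign*. Every other cluster is a *fragment*. Molecules are hubs or links according to their type. A link of type $(\alpha,w,c_1,c_2)$ is an *$\alpha$-link*.

A molecule consists of a full cage and one pointer. Its *position* $X$ is defined by placing the anchor particle at $X+\chi t_{\rm anchor}$. The particle at cage site $a$ is within distance $1$ of $X+\chi t_a$.

Given the cage, the possible pointer positions are exactly the *pointer cubes* $B(X+\chi t_s,\frac12)$, one for each label $s$. They all give the same internal energy. Up to a null set, each cube is a fundamental domain for $\mathbb Z^d$. We can therefore describe the pointer $y$ by its label $s$ and its *phase*
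$$\theta=y\bmod\mathbb Z^d\in\mathbb T^d .$$
Lebesgue measure becomes counting measure times Haar measure.

Let $y$ be any point of a pointer cube. By (T2), every open orthant based at $y$ contains a cage particle. All cage particles are at distance less than $r$ from $y$. This gives two facts.

- **(C1)** A cube containing the cage contains $y$.
- **(C2)** An open cube of radius at least $r$ containing $y$ contains a cage particle.

### 4.2. How the cage shields the pointer

**Lemma 5.** *Consider the cage of a molecule with position $X$ and sign $\chi$. Let $z$ have finite interaction with every cage particle and be at distance at least $2\Lambda$ from each. Then one of the following holds.*

*(a) The differences between $z$ and all cage particles and all points of the pointer cubes lie in the shoulder, or they all lie in the outer region.*

*(b) There are $v\in\mathcal A_{(\gamma,i,\sigma)}$ and $\eta=\pm1$ such that either*

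- *the molecule is a hub, $\chi=\eta\sigma$, and $z$ is near $X+\eta(v+t_b)$ for a site $b$ of type $\gamma$; or*
- *the molecule has type $\gamma$, $\chi=-\eta$, and $z$ is near $X+\eta(v-\sigma t_a)$ for a hub site $a$.*

*Here "near" means within $5$ for a cage site and within $9$ for a pointer site.*

In case (b), we say that $z$ is *docked*, and call the site $b$ or $a$ its *role*. For a pointer $y$ with label $s$, the difference $z-y$ then lies in the dock well belonging to $s$ and that role, whatever the phase of $y$. This is because $5.5<8$ and $9.5<16$.

*Proof.* Suppose first that no difference between $z$ and a cage particle lies in a dock. Let $y$ be in a pointer cube. By (C2), $z-y$ lies in neither the core nor a dock. The shell is thicker than the cage, so all the cage differences lie on one side of it. If they lie inside, so does $z-y$, by (C1). If they lie outside, so does $z-y$, by (C2). This is (a).

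Otherwise, one cage difference lies in a well of a dock $\eta B(v,10r)$, and hence within $r$ of $\eta v$. Then all cage differences lie in that dock, so all lie in its wells. For each cage site $a'$ there are therefore sites $a,b$, depending on $a'$, with
$$\big|z-X-\eta v-\chi t_{a'}-\eta(t_b-\sigma t_a)\big|<17 .$$
By (T1), the vector $\nu=\chi[a']+\eta[b]-\eta\sigma[a]$ does not depend on $a'$.

Its support has at most three elements, and there are at least eight cage sites. Choose $a'$ outside the support. The term $\chi[a']$ must cancel, which leaves two possibilities:
$$a'=a,\quad\chi=\eta\sigma,\quad\nu=\eta[b];\qquad\text{or}\qquad a'=b,\quad\chi=-\eta,\quad\nu=-\eta\sigma[a].$$
These are the alternatives in (b). The well in question has radius $4$ or $8$, which gives the stated distances. ∎

We record three consequences.

**(D1) Clusters dock as a whole.** If one particle of a cluster is docked to a molecule, then all are, with the same $v$ and $\eta$. Compare their differences with the core wells, using (T1). This shows that their roles form an assignment of sites as in Lemma 4. In particular, the roles are distinct and include at most one pointer site. Moreover, *a docked fragment that has a particle in a pointer role misses at least one cage role*, since otherwise it would be a molecule.

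**(D2) Docked molecules are hub–link pairs.** By uniqueness in Lemma 4, the roles in a docked molecule are its own sites. Docking between molecules is thus a symmetric relation between a hub and a link. If a link of sign $\chi$ is docked to a hub at end $i$, then
$$X_{\rm link}-X_{\rm hub}\in\chi Q_{c_i}. \tag{5}$$
Two docked molecules interact with energy $-g$. Two other molecules, of types $\tau$ and $\tau'$, interact with energy $n_\tau n_{\tau'}$ or $0$, independently of their pointers. To see this, apply Lemma 5(a) to one cage and then to the other.

**(D3) Each slot has at most one occupant.** A cluster docked through the port $(\gamma,i,\sigma)$ constrains only one entry of the molecule's label: slot $\sigma c_i$ for a hub, and slot $i$ for a link. The cluster lies in $X+\chi Q_{\sigma c_i}$ in the first case and in $X-\chi Q_{c_i}$ in the second. This cube is determined by the slot and has side $\Lambda$, so it cannot contain two clusters.

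### 4.3. Exact decoupling

For $0\le h\le1$, let $\mathbb P_h$ be the torus Gibbs measure with the additional weight
$$\Phi_h=\exp\Big(h\sum_{M\text{ hub}}\ \sum_{\alpha=1}^d\cos2\pi\theta_{M,\alpha}\Big).$$
The field $h$ only serves to select a Gibbs measure, and it will tend to zero.

The *skeleton* of a configuration is obtained by deleting the pointer of every molecule and marking the cages so obtained. Fragments are kept in full.

**Proposition 6.** *Under $\mathbb P_h$, given the skeleton, the phases of the molecules have density proportional to*
$$\Phi_h\prod\mathbf 1\big[\theta_{\rm link}-\theta_{\rm hub}\in A_{\alpha,i}\big]. \tag{6}$$
*The product runs over all pairs consisting of an $\alpha$-link and a hub docked at its end $i$, for all $\alpha$ and $i$. The law of the skeleton is invariant under all translations of the torus.*

*Proof.* The measure $d\omega$ factors into a translation-invariant measure on skeletons and Lebesgue measure for each pointer. The former is the measure $d\omega$ for the remaining particles, times counting measure on the markings.

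Fix a skeleton and all the phases. By Lemma 5, the Boltzmann weight is a constant times the indicator of the conditions in the table. We sum over the labels. By (D3), this sum factors over empty slots, slots occupied by fragments, and docked pairs of molecules.

*An empty slot* contributes a constant.

*A slot occupied by a fragment* also contributes a constant. Let $Z$ be the set of cage roles missing from the fragment. The pointer–cage conditions say exactly that the entry in this slot is a subset of $Z$.

- If the fragment has no particle in a pointer role, there are $2^{\#Z}$ choices.
- If it has one, then $Z\ne\emptyset$ by (D1), and the last row of the table prescribes the parity of the entry. There are exactly $2^{\#Z-1}$ subsets of either parity.

In both cases the count is independent of the phase.

*For two docked molecules*, all cage roles are present on both sides. Both label entries must therefore be empty. The parity condition becomes $\theta_{\rm link}-\theta_{\rm hub}\in A_{\alpha,i}$.

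This proves (6). The constants above, and the integral of (6), do not change when the skeleton is translated. This proves the last assertion. ∎

Say that a link *bridges* two hubs if it is docked to both. Put
$$F_\alpha=\sum_{x\in\omega}e^{2\pi ix_\alpha}.$$

**Corollary 7.** *Given the skeleton, the hub variables $\theta_{M,\alpha}$ form an XY model with field $h$ and with coupling $\kappa$ for each bridging $\alpha$-link. For any set $\mathcal H$ of hubs determined by the skeleton,*
$$\operatorname{Re}\mathbb E_hF_\alpha\ge\mathbb E_h\sum_{M\in\mathcal H}\cos2\pi\theta_{M,\alpha},\qquad
\mathbb E_0|F_\alpha|^2\ge\mathbb E_0\sum_{M,M'\in\mathcal H}\cos2\pi(\theta_{M,\alpha}-\theta_{M',\alpha}).$$

*Proof.* Fix the skeleton. Let $\Theta_\alpha$ consist of the $\alpha$-th phase coordinates of all hubs and all $\alpha$-links.

For an $\alpha$-link docked to a hub at end $i$, replace its coordinate $\alpha+i$ by the variable $\xi=\theta_{{\rm link},\alpha+i}-\theta_{{\rm hub},\alpha+i}$. The indices $\alpha,\alpha+1,\alpha+2$ are distinct because $d\ge3$. Thus (6) factors into $d$ independent blocks. Block $\alpha$ consists of $\Theta_\alpha$ and the variables $\xi$ of the $\alpha$-links. All remaining coordinates are independent and uniform.

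Integrating out the variables $\xi$ shows that $\Theta_\alpha$ has density proportional to
$$\prod f_i(\theta_{{\rm link},\alpha}-\theta_{{\rm hub},\alpha})\prod_{M\text{ hub}}e^{h\cos2\pi\theta_{M,\alpha}}. \tag{7}$$
Integrating out the links and using (3) proves the first assertion. All Fourier coefficients of (7) are nonnegative.

Each $\xi$ is a mixture of uniform variables on symmetric intervals of length at most $1$. So $e^{2\pi i\xi}$ has nonnegative mean. By independence of the blocks,
$$\mathbb E_h[F_\alpha\mid\text{skeleton},\Theta_\alpha]=F_\alpha^{\rm sk}+\sum_M\lambda_Me^{2\pi i\theta_{M,\alpha}}.$$
Here $F_\alpha^{\rm sk}$ is the sum over the particles of the skeleton, $M$ runs over hubs and $\alpha$-links, and the numbers $\lambda_M\ge1$ depend only on the skeleton.

Translation invariance of the skeleton gives $\mathbb E_hF_\alpha^{\rm sk}=0$. Positivity of the Fourier coefficients now gives the first inequality.

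For $h=0$, the density (7) is invariant under a common rotation, so the sum over $M$ has conditional mean zero given the skeleton. Jensen's inequality and the same positivity give the second inequality. ∎

## 5. Connectivity at low temperature

Call a point $z\in5D\mathbb Z^d$ of the torus *good* if both of the following hold:

1. some hub has its position in $B(z,2D)$;
2. any two hubs with positions in $B(z,7D)$ and mutual distance at most $9D$ are bridged by an $\alpha$-link, for every $\alpha$.

Goodness is determined by the skeleton, and also by the configuration in $B(z,50D)$.

**Proposition 8.** *There is a constant $C$ such that, for all $\beta>0$, $\mu\in I$, $h\in[0,1]$ and large $\ell$,*
$$\mathbb P_h\big(z\text{ is not good}\mid\omega\setminus B(z,300D)\big)\le Ce^{-\beta}.$$

We first show that there is room to insert a molecule with prescribed dockings.

**Lemma 9.** *Let $T$ be an open cube of side $\Lambda$. In an allowed configuration, let $\mathcal X$ be the set of positions of molecules within $39D$ of the centre of $T$. There is a map $c:\mathcal X\to\mathbb Z^d$ with the following property.*

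*For some of the points $Z\in\mathcal X$, prescribe a port $p(Z)$ with cell index $c(Z)$. Then there is $y\in T$ such that:*

- *$B(y-Z,100r)\subset Q_{c(Z)}$ for every $Z\in\mathcal X$;*
- *$\operatorname{dist}(y-Z,\mathcal A_{p(Z)})\le\frac12$ when a port is prescribed;*
- *$\operatorname{dist}(y-Z,\mathcal A\cup-\mathcal A)\ge20r$ otherwise.*

*Proof.* In each coordinate, the boundaries of the cubes $Z+Q_c$ cut the side of $T$ into at most $N+1$ intervals. Take the middle third of a longest one. The product of these intervals is a box $T'$ whose sides exceed $10\prod_cq_c$.

For each $Z$, the set $T'-Z$ lies in a single cube $Q_{c(Z)}$, at distance more than $200r$ from its boundary. The map $c$ is injective, because molecule positions are more than $\Lambda$ apart.

We choose $y\in\mathbb Z^d$ by specifying its residue modulo each prime $q_c$. Fix $c\in\mathcal C$. There is at most one $Z$ with $c(Z)=c$, and at most one $Z'$ with $c(Z')=-c$. Let $\bar Z$ be an integer point nearest to $Z$, or $0$ if $Z$ does not exist. Require
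$$y\equiv\bar Z+s\pmod{q_c},$$
where $s\in S_{p(Z)}$ if a port is prescribed, and $s\in S_0$ otherwise. Each of the three choices of $s$ gives the required conclusion for $Z$.

A choice fails for $Z'$ only if, for some $s'\in S$, the sum $s+s'$ is within $20r$ of $Z'-\bar Z$ modulo $q_c$. By (2) and the size of $q_c$, at most one unordered pair $\{s,s'\}$ has this property. So at least one of the three choices works.

By the Chinese remainder theorem, some integer point of $T'$ has all the chosen residues. ∎

The first and third conclusions ensure that a molecule placed at $y$ avoids the shells, and all docks other than the prescribed ones.

*Proof of Proposition 8.* Let $V=B(z,300D)$ and take $\mu=-W$ for now. A molecule of type $\tau$ has self-energy $E_\tau$. A fragment of type $\tau$ with $k$ particles, $1\le k<n_\tau$, has self-energy
$$Wk-J_\tau\binom k2=W\frac{k(n_\tau-k)}{n_\tau-1}+E_\tau\frac{k(k-1)}{n_\tau(n_\tau-1)}\ge W-2Ng .$$

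Suppose $z$ is not good. We show that the energy can be lowered by at least $2$ by deleting and inserting particles in $V$. The set of possible insertions will have $d\omega$-measure bounded below by a positive constant. For a pure deletion this set is $\{\emptyset\}$, which has measure $1$.

In each case below, we assume that the earlier cases do not apply. We identify molecules with their positions.

**Case 1: a fragment meets $B(z,200D)$.** Its interaction with all other clusters is at least $-Nn^2g$. Deleting it lowers the energy by at least $W-2Ng-Nn^2g=2$.

From now on, molecules in $B(z,150D)$ interact only with molecules.

**Case 2: a link in $B(z,150D)$ is docked to fewer than two hubs.** Deleting it lowers the energy by at least $\frac32g-g\ge2$.

**Case 3: a hub in $B(z,150D)$ is within distance $D$ of another hub.** These two hubs interact with energy $n^2$. Deleting the first lowers the energy by at least
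$$n^2-2Ng-Ng=N^2n_0n\ge2 .$$

**Case 4: there is no hub in $B(z,2D)$.** Delete all links within $39D$ of $z$. By (D3), a link is docked to at most two hubs, so this costs at most $Ng/2$.

Apply Lemma 9 to $T=B(z,\Lambda/2)$ with no prescribed ports. Insert a hub of sign $+1$, with its cage particles in the cubes $B(y+t_a,\frac14)$ and its pointer in any pointer cube. It has zero interaction with all other particles. The energy decreases by at least $2Ng-Ng/2\ge2$.

**Case 5: two hubs $X,X'\in B(z,7D)$ with $|X-X'|\le9D$ are not bridged by an $\alpha$-link.** Choose $w\in\{-18,\dots,18\}^d$ with $|X'-X-Dw/2|\le D/4$. Consider the points
$$P_u=X+\Lambda(20Ke_2+u),\qquad u\in U_{\alpha,w}.$$
Call $u$ *blocked* if some molecule has its position in $B(P_u,3\Lambda)$. We claim that some $u$ is not blocked.

A blocking molecule is either a hub $Y$, or a link docked at end $1$ to a hub $Y$. In both cases $|Y-X|\le41D$. Since Case 3 does not apply, there are at most $100^d$ such hubs. Each hub itself blocks at most one $u$.

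Suppose a blocking link has sign $\chi$ and first cell index $20Ke_2+u'$. By (5),
$$\big|\,u-\chi u'+(1-\chi)20Ke_2-(Y-X)/\Lambda\,\big|<4 .$$
For fixed $Y$ there are three possibilities.

- If $\chi=-1$, then (2) determines the pair $\{u,u'\}$. At most two values of $u$ are blocked in this way.
- If $\chi=+1$ and $Y\ne X$, then $u\ne u'$, because $|Y-X|>D$. By (2), at most one value of $u$ is blocked in this way.
- If $\chi=+1$ and $Y=X$, then $u'=u$. The type of the link therefore begins with $(\alpha,w)$. By (4) and (5), the hub at its other end is within $D/2+2\Lambda<D$ of $X'$, so it is $X'$. This contradicts the assumption of Case 5.

Thus at most $4\cdot100^d$ values are blocked, which proves the claim.

Take an unblocked $u$, put $c_1=20Ke_2+u$, and apply Lemma 9 to $T=X+Q_{c_1}$. Then $c(X)=c_1$. The index $c_2=c(X')$ satisfies $|c_1-c_2-(X'-X)/\Lambda|<1$, so $\gamma=(\alpha,w,c_1,c_2)$ is a link type.

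Prescribe the ports $(\gamma,1,\chi_X)$ and $(\gamma,2,\chi_{X'})$, where $\chi_X$ and $\chi_{X'}$ are the signs of the two hubs. With the resulting point $y$, insert a cage of type $\gamma$ with particles in the cubes $B(y+t_b,\frac14)$. It is more than $2\Lambda$ from all other clusters, is compatible with all other cages, and is docked exactly to $X$ and $X'$.

It remains to choose pointers. Delete the pointers of $X$, of $X'$, and of all links previously docked to either. Insert new pointers for these molecules and for the new link, using labels with all entries empty. Choose the two hub phases arbitrarily. Choose each link phase subject to its two constraints in (6); the admissible set has measure at least $\min f_1\cdot\min f_2>0$.

No fragments are involved, and the relevant label entries of all other hubs are already empty. The new configuration is therefore allowed. Its energy is lower by at least
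$$2g-\tfrac32g-Nn_0n=Nn_0n\ge2 .$$

These cases are exhaustive. In each, the particle number changes by at most $Nn$. So the energy decreases by at least $1$ for every $\mu\in I$. The factor $\Phi_h$ changes by a bounded ratio.

**From energy to probability.** Fix the configuration outside $V$, and let $R(\xi)$ be the unnormalized weight of a configuration $\xi\subset V$. We have shown that
$$R(\xi)\,\mathbf 1[z\text{ is not good}]\le C'e^{-\beta}\sum_{\xi'\subset\xi}\int R(\xi'\cup\zeta)\,d\zeta ,$$
where $\zeta$ ranges over finite configurations in $V$. Integrate over $\xi$, and apply twice the identity
$$\int\sum_{\xi'\subset\xi}G(\xi',\xi\setminus\xi')\,d\xi=\iint G(\xi',\xi'')\,d\xi'\,d\xi''.$$
This gives
$$\int R(\xi)\,\mathbf 1[z\text{ is not good}]\,d\xi\le C'e^{-\beta}e^{\operatorname{vol}V}\int2^{\#\xi}R(\xi)\,d\xi .$$
The hard core bounds $\#\xi$ by a constant, and the proposition follows. ∎

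## 6. Proof of Theorem 1

The points $z\in5D\mathbb Z^d$ form a discrete torus with $\ell^d$ vertices. Give its nearest-neighbour edges coupling $\kappa$. Add one extra vertex with spin fixed at $0$, joined to every $z$ with coupling $h\le\kappa$.

Let $O$ be the set of edges whose endpoints in the torus are all good. Proposition 8 shows that an edge belongs to $O$ with probability at least $1-2Ce^{-\beta}$, conditionally on the states of all edges whose torus endpoints are more than $400D$ from its own. By [20], there is $\beta_0$ such that $O$ dominates percolation with parameter $p_\kappa$ whenever $\beta\ge\beta_0$. This $\beta_0$ does not depend on $\ell$, $h$ or $\mu\in I$.

For each good $z$, choose a hub in $B(z,2D)$ by a rule depending only on the skeleton. These hubs are distinct, and hubs chosen at adjacent good points are bridged for every $\alpha$.

By Corollary 7 and Ginibre's inequality, their correlations given the skeleton are at least those of $\langle\cdot\rangle_O$. A point that is not good is isolated in $O$, so its correlations with other vertices vanish. Corollary 7 and Lemma 3 therefore give
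$$\mathbb E_0|F_\alpha|^2\ge\sum_{z\ne z'}\langle C_{zz'}\rangle_*\quad(h=0),\qquad
\operatorname{Re}\mathbb E_hF_\alpha\ge\sum_z\langle\cos2\pi\theta_z\rangle_* . \tag{8}$$

**Part (b).** By (1), the first bound in (8) is at least $\frac12\ell^{2d}-\ell^d$. Since $L=5D\ell$, this proves (b).

**Part (a).** Take $h=2\ell^{-d}$. Let $m=\ell^{-d}\sum_z\cos2\pi\theta_z$, and let $\langle\cdot\rangle$ be the zero-field expectation in (1). Rotation invariance and (1) give $\langle m^2\rangle\ge\frac14$. Since $m$ is symmetric and $|m|\le1$,
$$\langle m\rangle_*=\frac{\langle me^m\rangle}{\langle e^m\rangle}=\frac{\langle m\sinh m\rangle}{\langle\cosh m\rangle}\ge\frac{\langle m^2\rangle}{\cosh1}\ge\frac18 .$$
The measure $\mathbb P_h$ is $\mathbb Z^d$-invariant, so (8) yields
$$\mathbb E_h\sum_{x\in\omega\cap[0,1)^d}\cos2\pi x_\alpha\ge\frac1{8(5D)^d},\qquad\alpha=1,\dots,d. \tag{9}$$

Extend the configurations periodically to $\mathbb R^d$ and let $\ell\to\infty$. In any fixed bounded region, their laws have uniformly bounded densities with respect to $d\omega$. Indeed, the hard core and the finite range bound the conditional weight of any configuration relative to that of the empty one.

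By weak-* compactness and a diagonal argument, a subsequence converges on all bounded measurable local functions. The limit $\mathbb P$ is a $\mathbb Z^d$-invariant measure on allowed configurations, and it satisfies (9).

The Gibbs kernel of a fixed bounded region maps bounded local functions to bounded local functions. The corresponding kernel of $\mathbb P_h$ differs from it by $O(h)$ in total variation, and $h\to0$. Hence $\mathbb P$ satisfies the DLR equations for $\varphi$, with no field.

The one-particle density of $\mathbb P$ is bounded and $\mathbb Z^d$-periodic. By (9), its Fourier coefficient at $2\pi e_\alpha$ is nonzero for every $\alpha$. If translation by $t$ preserves $\mathbb P$, then $e^{2\pi it_\alpha}=1$ for every $\alpha$, so $t\in\mathbb Z^d$. ∎

## 7. Proof of Theorem 2

Choose $\kappa$ so large that the Ising version of (1) holds, and so that $j=e^{2\kappa}-1$ is an integer. Modify the construction in three ways.

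1. Give every label an additional entry, its *colour*. Hub colours lie in $\{-1,1,2\}$, and link colours lie in $\{-j,\dots,j\}$. Make the choices of Sections 3.3 and 3.4 for this larger set of sites.
2. In the last row of the table, replace $\mathbf 1[x\notin A_{\alpha,i}]$ by the indicator that the product of the two colours is negative.
3. Add a constant $\varepsilon>0$ to $\varphi$ in the anchor–pointer core wells of hub labels with positive colour.

The proof of Proposition 6 applies with colours in place of phases. Fragments again contribute factors independent of the colours. Docked molecules must have colours with nonnegative product.

Proposition 8 holds with a constant independent of $\varepsilon$. In its proof, give each inserted hub pointer colour $-1$ and each inserted link pointer colour $0$. All colour constraints are then satisfied, and no move gains less energy than before.

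Choose $\varepsilon$ so small that $\beta_c=(\log2)/\varepsilon$ exceeds the threshold $\beta_0$ for domination in Section 6. Let $s_M=\pm1$ be the sign of the colour of hub $M$. At $\beta_c$ the two signs have equal weight, because $2e^{-\beta_c\varepsilon}=1$.

A bridging link has $j+1=e^{2\kappa}$ admissible colours if its hubs have equal spins, and one otherwise. Other links contribute constants. So, given the skeleton, the spins $s_M$ form a zero-field ferromagnetic Ising model with coupling $\kappa$ per bridge. Lemma 3 and (1), used as in Section 6, give
$$\mathbb E\Big(\sum_Ms_M\Big)^2\ge\tfrac12\ell^{2d}-\ell^d .$$

Given the skeleton, $\mathcal E$ equals a constant plus $\frac\varepsilon2\sum_Ms_M$, and this sum has mean zero. Hence, at $\beta_c$ and for every $\mu\in I$,
$$\liminf_{L\to\infty}\operatorname{Var}(L^{-d}\mathcal E)>0. \tag{10}$$

Let $Z_L$ be the torus partition function, and let $p(\beta)=\lim L^{-d}\log Z_L(\beta)$, which is $\beta$ times the pressure. The limit exists and agrees with the free-boundary limit [4], since for a step potential the boundary condition changes $\log Z_L$ by $O(L^{d-1})$.

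Suppose $p$ were differentiable at $\beta_c$. Since $\mathbb Ee^{t\mathcal E}=Z_L(\beta_c-t)/Z_L(\beta_c)$, the exponential Chebyshev inequality would give $L^{-d}\mathcal E\to-p'(\beta_c)$ in probability. These variables are uniformly bounded, so their variance would tend to zero. This contradicts (10). ∎
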